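\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Mx}{{\mathsf M}}
\newcommand{\ph}{\varphi}
\newcommand{\tmix}{\tau_{\rm mix}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Universality of cutoff for the fifteen puzzle}
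\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the fifteen puzzle has cutoff on every growing family of graphs that satisfy, uniformly, volume doubling, a Poincar\'e inequality and local $2$-connectivity. No symmetry is assumed. If the graph has $N$ vertices and $\lambda$ is the spectral gap of one tile, the mixing time is $(\log N+O(1))/2\lambda$, and the profile is Gaussian. At twice this time we find every transition probability up to a factor $1+o(1)$, which gives cutoff in separation and in uniform distance.
\end{abstract}

\section{Introduction}
The fifteen puzzle is played with numbered tiles that fill every cell of a tray but one, the \emph{hole}. The tray can be any finite connected graph $G=(V,E)$, a move being the exchange of the hole with a neighboring tile. Let $N=|V|$ and let $\Delta$ be the largest degree. Following Morris and Raymer \cite{MR}, we use the name \emph{Loyd process} for the Markov chain that makes each available move with probability $1/2\Delta$ and otherwise stays put.

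The state space is given by a theorem of R.~M.~Wilson \cite{RW}. Suppose that $G$ is $2$-connected and is neither a cycle nor one exceptional graph on seven vertices. If $G$ is not bipartite, all configurations communicate. If $G$ is bipartite there are two classes. They are told apart by the invariant $\omega$, the sign of the configuration times the color $\pm1$ of the hole's vertex.

Diaconis \cite{Di} asked for the mixing time on the $n\times n$ torus. Morris and Raymer proved that
\[
cn^4\log n\le\tmix\le Cn^4\log^2n .
\]
Chu and Hough \cite{CH} removed the extra logarithm and found the scaling limit of one tile. Recently Hough \cite{Ho} proved cutoff, with explicit constants, on the tori $\Z_n^d$ and on the square $\{1,\dots,n\}^2$. His upper bound holds in $L^2$, and his proof uses the translations and reflections of the lattice. He leaves open the width of the window and the case of the box $\{1,\dots,n\}^d$ for $d\ge3$.

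Our main result is that cutoff does not need a lattice. We call a graph a \emph{board} if it satisfies volume doubling and a Poincar\'e inequality, and if the hole can get around any tile by a short detour (see Section \ref{defs}). Examples are boxes and tori of fixed dimension and any shape, grids with an arbitrary set of diagonals added, and all vertex-transitive doubling graphs other than cycles. We show that on every board
\[
\tmix(\epsilon)=\frac{\log N+O_\epsilon(1)}{2\lambda},\qquad \lambda\asymp\frac1{N\,{\rm diam}(G)^2},
\]
where $\lambda$ is the spectral gap of one tile. We find the limit profile in total variation and in $L^2$. At twice the mixing time we prove a local limit theorem, uniform over all pairs of configurations, and deduce cutoff in separation and in uniform distance. We also show that on a large board the whole puzzle has exactly the spectral gap of one tile, as happens for the interchange process \cite{CLR}. The two questions of Hough just mentioned are answered as special cases. Our constants depend on the doubling constant, so the theorem does not cover expanders or tori of growing dimension.

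For the upper bound we follow the outline of \cite{Ho}. Eigenfunctions are sorted by the number $k$ of tiles they involve. Small $k$ is compared with independent tiles, and large $k$ with random $3$-cycles in regions of the board; $3$-cycles were already used in \cite{CH}. The main new step is the comparison for small $k$. We build flows that move one tile optimally and are concentrated near that tile, and we show that the flows of different tiles are nearly orthogonal. This needs no symmetry, and the relative error is a power of $k/N$, which is small enough to see inside the window.

For the lower bound we construct approximate eigenfunctions for each fixed $k$. The two bounds together identify the density of the chain as the exponential of a statistic of the kind introduced by D.~B.~Wilson \cite{DW}. Reading a profile from finitely many levels of the spectrum follows Teyssier \cite{Te}, and the Gaussian shape is the one found by Lacoin \cite{La} for exclusion on the circle.

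\section{Mixing time, boards and the harmonic extension}\label{defs}
Let $P$ be the transition matrix of the Loyd process and $\pi$ the uniform measure on a communicating class $\Omega$. The mixing time $\tmix(\epsilon)$ is the least $t$ such that $\|P^t(\eta,\cdot)-\pi\|_{TV}\le\epsilon$ for all $\eta\in\Omega$. The uniform and separation distances are
\[
d_\infty(t)=\max_{\eta,\xi\in\Omega}\Bigl|\frac{P^t(\eta,\xi)}{\pi(\xi)}-1\Bigr|,\qquad
\sep(t)=\max_{\eta,\xi\in\Omega}\Bigl(1-\frac{P^t(\eta,\xi)}{\pi(\xi)}\Bigr).
\]

\subsection{Boards}
Write $D$ for the diameter of $G$, $B(x,r)$ for the closed ball, $u_B$ for the average of $u$ over $B$, and $|\nabla u|(x)=\max_{y\sim x}|u(x)-u(y)|$. Fix $A\ge2$ and put $q=2-1/A$. We call $G$ an \emph{$A$-board} if the following hold for all $x\in V$, all real $r>0$ and all $u$.
\begin{enumerate}
\item[(D)] $|B(x,2r)|\le A|B(x,r)|$.
\item[(P)] $\bigl(|u-u_{B(x,r)}|\bigr)_{B(x,r)}\le Ar\bigl((|\nabla u|^q)_{B(x,Ar)}\bigr)^{1/q}$.
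\item[(C)] Any two neighbors of $x$ are joined in $G-x$ by a path of length at most $A$.
\end{enumerate}
By the theorem of Keith and Zhong \cite{KZ}, applied to the metric graph, (P) follows from (D) and the usual Poincar\'e inequality with $q=2$, after enlarging $A$. So (D) and (P) are the conditions that characterize Gaussian heat kernel bounds \cite{De}. They hold for boxes and tori, and they are stable under quasi-isometries of bounded degree graphs \cite{CS}.

For vertex-transitive graphs of degree at least $3$, (D) implies the other two conditions with a larger $A$. Indeed, (P) follows with $q=1$ by the usual averaging over geodesics. If (C) failed along a sequence, a local limit would be an infinite transitive graph of degree at least $3$ with a cut vertex. Such a graph has more than two ends and grows exponentially, contradicting (D).

From now on $G$ is an $A$-board and $N$ is large. Constants $c,C>0$ depend only on $A$ unless we say otherwise. Norms and inner products refer to counting measure. Let $L_G$ be the graph Laplacian, $\cE_G(u)=\ip u{L_Gu}$, and let $\gamma_G$ be the gap of $L_G$. We use four standard facts.
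\begin{enumerate}
\item[(G1)] By (D), $\Delta\le A$, and for some $\beta=\beta(A)\ge1$ we have $|B(x,r)|\le Cr^\beta$ for $r\ge1$ and $|B(x,r)|\ge cN(r/D)^\beta$ for $r\le D$. In particular $D\ge cN^{1/\beta}$.

\item[(G2)] The maximal function $\Mx w(x)=\sup_r((w^q)_{B(x,r)})^{1/q}$ of $w\ge0$ satisfies $\|\Mx w\|\le C\|w\|$ and $|\{\Mx w>\ell\}|\le C\ell^{-q}\sum_{w>\ell/2}w^q$. If $|\nabla u|\le w$, then by \cite[Theorem 3.2]{HK}
\[
|u(x)-u(y)|\le Cd(x,y)\bigl(\Mx w(x)+\Mx w(y)\bigr).
\]

\item[(G3)] For $r\ge1$ there is a partition of $V$ into cells $Q$, each satisfying $B(z,r/4)\subset Q\subset B(z,2r)$ for some $z$, that cuts at most $CN/r$ edges. To get one, give the points $z$ of a maximal $r$-separated set independent uniform delays $\zeta_z\in[0,r/4]$, and assign $x$ to the $z$ minimizing $d(x,z)+\zeta_z$. Boundedly many points compete for an edge, so it is cut with probability at most $C/r$.

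\item[(G4)] We have $\gamma_G\asymp D^{-2}$, by (G2) and the test function $d(x,\cdot)$. Averaging over cells gives $\|u\|^2\le Cr^2\cE_G(u)+CN^{-1}(D/r)^\beta\|u\|_1^2$ for $r\le D$. By Nash's argument \cite{DS}, any network on $V$ whose Laplacian satisfies $L'\ge cL_G$ therefore has
\[
e^{-sL'}(x,x)\le CN^{-1}(D^2/s)^{\beta/2},\qquad 0<s\le D^2 .
\]
\end{enumerate}

\subsection{Functions of $k$ tiles}
Let $M=N-1$. A configuration is an ordering $\eta=(\eta_0,\dots,\eta_M)$ of $V$, where $\eta_0$ is the position of the hole and $\eta_i$ that of tile $i$. Let $\cX$ be the set of all $N!$ configurations. Permutations of $V$ act on functions by $\sigma F(\eta)=F(\sigma^{-1}\eta)$, and $\tau_{xy}$ denotes a transposition. Put $F_h=F{\bf 1}\{\eta_0=h\}$. We orient each edge once, and always write it as $e=(h,h')$. Then $P=I-L/2\Delta$, where $0\le L\le2\Delta$ and
\[
\cE(F):=\ip F{LF}=\sum_e\|\nabla_eF\|^2,\qquad \nabla_eF=\tau_eF_{h'}-F_h .
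\]
Since permutations act isometrically, $\|(e^{-sL}F)_h\|\le\sum_ye^{-sL_G}(h,y)\|F_y\|$. Apply this to $e^{sL}F$ with $s=D^2/2$ and use (G4). We find that if $F$ is a combination of eigenvectors of $L$ with eigenvalues at most $\gamma_G$, then
\begin{equation}\label{flat}
\|F_h\|^2\le C\|F\|^2/N\qquad\mbox{for all }h.
\end{equation}

Let $\cF_k$ be the space of functions $F(h,X)$ of the position $h$ of the hole and the positions $X=(x_1,\dots,x_k)$ of the first $k$ tiles. We regard it as a subspace of $\ell^2(V^{k+1})$, extending by zero when two coordinates agree, and write $F_h=F(h,\cdot)$. Let $\cH_k\subset\cF_k$ consist of the functions whose sum over each $x_i$ vanishes. Both spaces are preserved by $L^+=L$ and by $L^-=\sgn\cdot L\cdot\sgn$. The energy of $L^\pm$ is $\sum_e\|\nabla_eF\|^2$ with
\[
\nabla_eF(X)=\pm F(h',\tau_eX)-F(h,X).
\]

Let $\cV_k\subset\ell^2(\cX)$ be the span of all functions of the hole and at most $k$ tiles. By Young's rule, $F\in\cV_k$ exactly when each $F_h$ involves only representations of ${\rm Sym}(V\setminus h)$ whose first row has length at least $M-k$. For $\sgn\cdot\cV_k$ the same holds with the first column.

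The space $\cH_k$ is orthogonal to $\cV_{k-1}$. Indeed, by inclusion-exclusion over collisions, the conditional expectation of a function of the hole and any $k-1$ tiles, given $(h,X)$, is a sum of functions that each omit some $x_i$. It follows that $\cV_k\ominus\cV_{k-1}$ is spanned by the $\binom Mk$ relabeled copies of $\cH_k$.

\subsection{The harmonic extension}
The states $(h,x)$ of the hole and one tile form the \emph{pair graph}. The states with a given $x$ form a copy of $G-x$, the \emph{fiber} over $x$. The other edges join $(y,x)$ to $(x,y)$ for $x\sim y$.

Choose a neighbor $x^+$ of each $x$. The harmonic extension of a function $u$ on $V$ is the function $U\in\cF_1$ of least energy with $U(x^+,x)=u(x)$ for all $x$. Define $\cL$ by $\ip u{\cL u}=\cE(U)$. As a Schur complement, $\cL$ is the Laplacian of a network on $V$. Let $0=\mu_0<\mu_1\le\cdots$ be its eigenvalues, $\ph_j$ orthonormal eigenfunctions, and $\Phi_j$ their harmonic extensions. Thus
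\begin{equation}\label{weak}
\sum_e\ip{\nabla_e\Phi_j}{\nabla_eU}=\mu_j\sum_x\ph_j(x)U(x^+,x),\qquad U\in\cF_1 .
\end{equation}
Let $g_j(x)^2$ be the energy of $\Phi_j$ on the edges that meet the fiber over $x$. By (C) and the maximum principle in the fiber,
\begin{equation}\label{corr}
\sum_xg_j(x)^2\le2\mu_j,\qquad |\Phi_j(h,x)-\ph_j(x)|\le Cg_j(x)\quad(h\ne x).
\end{equation}

For a function $a$ of sum zero on the neighbors of $x$, let $\rho_x(a)$ be the least energy of a flow on $G-x$ with divergence $a$. By (C), $\rho_x(a)\asymp\|a\|^2$. The tile moves of a flow on the pair graph define a flow $\theta$ on $G$. So Thomson's principle gives, for $f$ of sum zero,
\begin{equation}\label{thomson}
\ip f{\cL^{-1}f}=\min_{\dv\theta=f}\cR(\theta),\qquad
\cR(\theta)=\|\theta\|^2+\sum_x\rho_x\bigl(\theta(x,\cdot)-\dv\theta(x)\delta_{x^+}\bigr).
\end{equation}
Hence $cL_G\le\cL\le L_G$ and $\cL^{-1}\ge(1+c)L_G^{-1}-C$. In particular
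\begin{equation}\label{slower}
cD^{-2}\le\mu_1\le(1-c)\gamma_G .
\end{equation}
We put $\gamma=\mu_1/N$. For $K\ge3$ let $J_K$ be the largest $j$ with $\mu_j\le K\mu_1$, and let $J=J_3$. By (G4),
\begin{equation}\label{sup}
J_K\le K^C,\qquad\|\ph_j\|_\infty^2\le K^C/N\quad(j\le J_K).
\end{equation}

\section{Mixing time: main theorem}
Let $P_1$ be the transition matrix for the positions of the hole and one tile, and let $\lambda$ be its spectral gap. With $T=t/2\Delta$, define
\[
v(t)=N(\tr P_1^t-1),\qquad
S_t(\eta,\xi)=N\sum_{j=1}^Je^{-T\mu_j/N}\sum_{i=0}^M\ph_j(\eta_i)\ph_j(\xi_i).
\]

\begin{theorem}\label{main}
Fix $A$ and consider any sequence of $A$-boards with $N\to\infty$.
\begin{enumerate}
\item[(i)] We have $\lambda\asymp1/ND^2$. For large $N$, the Loyd process has spectral gap exactly $\lambda$.
\item[(ii)] If $2\lambda t=\log N+O(1)$, then $v(2t)\asymp Ne^{-2\lambda t}$ with constants depending only on $A$. Uniformly in $\eta\in\Omega$,
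\[
\|P^t(\eta,\cdot)-\pi\|_{TV}=\erf\sqrt{v(2t)/8}+o(1),\qquad
\Bigl\|\frac{P^t(\eta,\cdot)}\pi-1\Bigr\|_{L^2(\pi)}^2=e^{v(2t)}-1+o(1).
\]
\item[(iii)] If $\lambda t=\log N+O(1)$, then uniformly in $\eta,\xi\in\Omega$,
\[
P^t(\eta,\xi)=(1+o(1))\,e^{S_t(\eta,\xi)}\,\pi(\xi).
\]
Moreover $d_\infty(t)=e^{v(t)}-1+o(1)$, and $1-e^{-cv(t)}-o(1)\le\sep(t)\le1-e^{-v(t)}+o(1)$.
\end{enumerate}
Thus there is cutoff at $\log N/2\lambda$ in total variation and $L^2$, and at $\log N/\lambda$ in separation and uniform distance. Each window has order exactly $1/\lambda$.
\end{theorem}

On lattices everything is explicit. Let $\kappa_d-1$ be the effective resistance between $e_1$ and $-e_1$ in $\Z^d\setminus\{0\}$. This gives the constant of \cite{CH,Ho}; in particular $\kappa_2=\pi-1$.

\begin{corollary}\label{lattice}
Fix $d\ge2$ and $s\in\mathbf R$. Let $(a,b)=(4,2d)$ for the torus $\Z_n^d$, and $(a,b)=(1,d)$ for the box $\{1,\dots,n\}^d$. Let
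\[
t=\Bigl\lfloor\frac{2d\kappa_d}{a\pi^2}\,n^{d+2}(d\log n+s)\Bigr\rfloor .
\]
Then, as $n\to\infty$,
\[
\|P^t(\eta,\cdot)-\pi\|_{TV}\to\erf\sqrt{be^{-s}/8},\qquad d_\infty(2t)\to e^{be^{-s}}-1,\qquad\sep(2t)\to1-e^{-be^{-s}}.
\]
\end{corollary}

The corollary is proved in Appendix B. The theorem follows from the next four lemmas. Let $\cU_k^\pm$ be the span of the eigenvectors of $L^\pm$ in $\cH_k$ with eigenvalue at most $5k\gamma$. Let $\cL_k$ be the sum over $i\le k$ of the operator $N^{-1}\min(\cL,3\mu_1)$ acting on $x_i$. It describes $k$ independent tiles.

\begin{lemma}\label{few}
There is $\epsilon_0=\epsilon_0(A)>0$ such that, for $1\le k\le\epsilon_0N$ and every unit vector $F\in\cU_k^\pm$,
\[
\ip F{L^\pm F}\ge\ip F{\cL_kF}-C(k/N)^ck\gamma .
\]
If $F\in\cU_k^+$ and $\bar F$ is its average over $h\in V$, then $\|F-\bar F\|^2\le Ck/N$.
\end{lemma}

\begin{lemma}\label{odd}
If $G$ is not bipartite and $0\le k\le\log N$, then $L^-\ge c/ND$ on $\cF_k$.
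\end{lemma}

\begin{lemma}\label{many}
Fix $0<\epsilon\le1/4$ and let $m=\lfloor\epsilon N\rfloor$. On the orthogonal complement of $\cV_m+\sgn\cdot\cV_m$ we have $L\ge c\epsilon^3\gamma_G$. If $2T\gamma\ge\log N-O(1)$, the trace of $P^{2t}$ on this space tends to $0$.
\end{lemma}

\begin{lemma}\label{trial}
Fix $k$ and let $1\le j_1,\dots,j_k\le J$. Let $\psi\in\cF_k$ equal $N^{-1/2}\prod_i\ph_{j_i}(x_i)$ when $h,x_1,\dots,x_k$ are distinct. There is a unit vector $\Psi\in\cH_k$ with
\[
\|\Psi-\psi\|=O(N^{-c}),\qquad\ip\Psi{L\Psi}\le(1+O(N^{-c}))\sum_i\mu_{j_i}/N .
\]
\end{lemma}

Lemmas \ref{odd} and \ref{many} are proved in Section \ref{cycles}, Lemma \ref{few} in Section \ref{indep}, and Lemma \ref{trial} in Section \ref{lower}.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\epsilon\le\min(\epsilon_0,1/4)$ so that $C\epsilon^c\le1/10$ in Lemma \ref{few}, and let $m=\lfloor\epsilon N\rfloor$. The spaces $\cV_m$ and $\sgn\cdot\cV_m$ are orthogonal. If $G$ is bipartite, multiplication by $\omega$ exchanges them and commutes with $L$.

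\medskip\noindent{\bf The spectral gap.}
The space $\cH_k$ lies in $\ell^2(V)\otimes\ell_0^2(V)^{\otimes k}$, where $\ell^2_0$ denotes functions of sum zero. There $\cL_k\ge k\gamma$. So Lemma \ref{few} gives
\begin{equation}\label{bottom}
L^\pm\ge(1-C(k/N)^c)k\gamma\quad\mbox{on }\cH_k,\qquad1\le k\le m .
\end{equation}
By Lemma \ref{trial}, the least eigenvalue of $L$ on $\cH_1$ is $(1+O(N^{-c}))\gamma$. On $\cH_0$ we have $L=L_G$. By (\ref{bottom}) and Lemmas \ref{odd} and \ref{many}, no positive eigenvalue of $L$ is smaller than this one. This proves (i), and also $2\Delta\lambda=(1+O(N^{-c}))\gamma$.

\medskip\noindent{\bf Traces.}
Let $t$ be as in (ii), so that $2T\gamma=\log N+O(1)$. Constants in this and the next two steps may depend on the $O(1)$ term. Put $\nu=N\sum_{j=1}^Je^{-2T\mu_j/N}$. Lemma \ref{few} and the minimax principle give, for $1\le k\le m$,
\begin{equation}\label{traces}
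\binom Mk\tr\bigl(e^{-2TL^\pm}\big|\cH_k\bigr)\le\frac{a^\pm}{k!}\Bigl[e^{2CT\gamma(k/N)^c}(\nu+o(1))\Bigr]^k+\frac{C^kN^{1-3k}}{k!},
\end{equation}
with $a^-=N$ and $a^+=1+o(1)$. The last term accounts for the eigenvalues above $5k\gamma$, of which there are at most $N^{k+1}$. The factor $a^\pm$ comes from the variable $h$. For the sign $+$, the second part of Lemma \ref{few} lets us add $3\gamma\|F-\bar F\|^2$ to the form $\cL_k$, which reduces this factor from $N$ to $1+O(N^{-2})$.

The bracket tends to $\nu+o(1)$ for fixed $k$. It is at most $C\sqrt k$ for all $k\le m$, as one sees by treating $k\le\sqrt N$ and $k>\sqrt N$ separately.

Let $Z(\eta,\xi)=N!\,P^t(\eta,\xi)$. Let $Z^{(k)}$ be the kernel, normalized in the same way, of $P^t$ composed with the projection onto $\cV_k\ominus\cV_{k-1}$. Write $\E$ for the average over $\cX\times\cX$. Then $\E(Z^{(k)})^2$ is the trace of $P^{2t}$ on that space. Hence $\E(Z^{(0)}-1)^2=o(1)$, and
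\begin{equation}\label{levels}
\E(Z^{(k)})^2\le\nu^k/k!+o(1)\quad(k\mbox{ fixed}),\qquad\E(Z^{(k)})^2\le(C\sqrt k)^k/k!\quad(1\le k\le m).
\end{equation}
If $G$ is not bipartite, the trace of $P^{2t}$ on $\sgn\cdot\cV_m$ is $o(1)$. This follows from Lemma \ref{odd} for $k\le\log N$, and from (\ref{traces}) with $N\le e^k$ for larger $k$.

\medskip\noindent{\bf The density.}
Fix $\eta$ and let $\xi$ be uniform. Then $S=S_t(\eta,\xi)$ has the form $\sum_ia_{i,\xi_i}$, for an array with zero row and column sums. Its entries are $O(N^{-1/2})$ by (\ref{sup}). So $S$ has variance $\nu N/M$, is asymptotically normal by Hoeffding's theorem \cite{Hoe}, and has uniformly Gaussian tails by Azuma's inequality.

Define polynomials $H_k$ by $e^{zs-z^2\nu/2}=\sum_kz^kH_k(s)$, so that $\E H_k(S)^2=\nu^k/k!+o(1)$. Modulo $\cV_{k-1}$, the function $H_k(S)$ is the sum over $k$-sets of tiles of the products $\prod a_{i,\xi_i}$. Therefore
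\[
\E\bigl(Z^{(k)}H_k(S)\bigr)=(1+o(1))\binom Mk\sum_{j_1,\dots,j_k}e^{-T\sum_i\mu_{j_i}/N}\ip{\Pi\psi}{P^t\Pi\psi},
\]
where $\Pi$ is the projection onto $\cH_k$ and $\psi$ is as in Lemma \ref{trial}. By (\ref{bottom}), $P^t$ has norm $O(N^{-k/2})$ on $\cH_k$. So replacing $\Pi\psi$ by $\Psi$ changes the right side by $o(1)$. Jensen's inequality gives
\[
\ip\Psi{P^t\Psi}\ge\ip\Psi{P\Psi}^t\ge(1-o(1))e^{-T\sum_i\mu_{j_i}/N}.
\]
Thus $\E(Z^{(k)}H_k(S))\ge\nu^k/k!-o(1)$. With (\ref{levels}) this forces $\E(Z^{(k)}-H_k(S))^2\to0$.

Let $Y_t=e^{S_t-\nu/2}$. Put $\widetilde Y=Y_t$ if $G$ is not bipartite, and $\widetilde Y=(1+\omega(\eta)\omega(\xi))Y_t$ if it is. Summing over $k$, with (\ref{levels}) and Lemma \ref{many} controlling the tail, we get $\E(Z-\widetilde Y)^2\to0$.

\medskip\noindent{\bf Every starting state.}
Write $\|\cdot\|_*$ for the $L^2$ norm under the uniform probability on $\cX$. By relabeling the tiles, $\|Z(\eta,\cdot)-\widetilde Y(\eta,\cdot)\|_*$ is a function $u$ of $\eta_0$ alone. We have shown that the average of $u^2$ tends to $0$.

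For each edge $e$ take any $\eta$ with $\eta_0=h$. Then
\[
\sum_e\|Z(\eta,\cdot)-Z(\tau_e\eta,\cdot)\|_*^2=N\tr(LP^{2t})\le CN\gamma,
\]
because for $s=\lceil1/\gamma\rceil$ we have $\|LP^{2s}\|\le C\gamma$ and $\tr P^{2(t-s)}\le C$. Replacing $\eta$ by $\tau_e\eta$ changes $S$ by at most $C\sum_{j\le J}|\ph_j(h)-\ph_j(h')|$, so the corresponding sum for $\widetilde Y$ is at most $C\mu_1$. Hence $\cE_G(u)\le C/D^2$. By Cauchy--Schwarz along a geodesic, $u$ oscillates by at most $C/\sqrt D$. So $\max u\to0$, that is,
\begin{equation}\label{density}
\max_{\eta\in\Omega}\|P^t(\eta,\cdot)/\pi-Y_t(\eta,\cdot)\|_{L^2(\pi)}\to0 .
\end{equation}

\medskip\noindent{\bf Conclusion.}
Exchanging two tiles changes $S$ by $O(N^{-1/2})$, so $S$ has the same limit law on $\Omega$ as on $\cX$. By (\ref{traces}),
\[
\nu-o(1)\le\E(Z^{(1)})^2\le M\tr(P^{2t}|\cH_1)\le\nu+o(1),
\]
so $v(2t)=\nu+o(1)$. Also $Ne^{-2T\gamma}\le\nu\le JNe^{-2T\gamma}$. Now (ii) follows from (\ref{density}) by two Gaussian integrals.

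For (iii), write $t=t_1+t_2$ with $|t_1-t_2|\le1$. By reversibility and (\ref{density}), $P^t(\eta,\xi)/\pi(\xi)$ is within $o(1)$ of the mean of $Y_{t_1}(\eta,\cdot)Y_{t_2}(\xi,\cdot)$. The covariance of $S_{t_1}(\eta,\cdot)$ and $S_{t_2}(\xi,\cdot)$ is $S_t(\eta,\xi)N/M$. Hoeffding's theorem for their sum shows that this mean is $e^{S_t(\eta,\xi)}+o(1)$. Since $|S_t(\eta,\xi)|\le S_t(\eta,\eta)=v(t)+o(1)$, only the lower bound on separation remains.

By (\ref{sup}), the matrix $N^{-1}-c\ph_1(x)\ph_1(y)$ is doubly stochastic for a small $c=c(A)$. It is therefore an average of permutation matrices, so some $\xi$ has $S_t(\eta,\xi)\le-cNe^{-T\gamma}\le-cS_t(\eta,\eta)/J$. Exchanging two tiles, if necessary, puts $\xi$ in $\Omega$ at a cost of $o(1)$.
\end{proof}

\section{Comparison of the Loyd chain with random $3$-cycles}\label{cycles}
If a sequence of moves along edges $e_1,e_2,\dots$ takes the hole from $x$ to $y$ and has product $\sigma$, then
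\begin{equation}\label{tele}
\|\sigma F_x-F_y\|\le\sum_l\|\nabla_{e_l}F\| .
\end{equation}
Call $\sigma$ \emph{local at $x$} if it is supported in $B(x,8)$ and some walk from $x$ to $\sigma x$ has length $l\le2$ with $(-1)^l=\sgn\sigma$. We claim that such a $\sigma$ can be carried out, with the hole starting at $x$, by at most $C$ moves inside $B(x,C_1)$, for a constant $C_1$.

Take a spanning tree of $B(x,A+10)$. For every two tree edges with a common vertex, add a detour around that vertex given by (C). Adjacent tree edges then lie on a common cycle, so the vertices obtained induce a $2$-connected graph of bounded size. It has more than seven vertices. It is not a cycle, since by (C) the vertex $x$ lies on a short cycle, and some vertex of that cycle has degree at least $3$. The claim now follows from Wilson's theorem \cite{RW}.

Given $F$, let $w(x)^2=\sum_{e\subset B(x,C_1)}\|\nabla_eF\|^2$, so that $\|w\|^2\le C\cE(F)$. For a path $p$ let $w(p)=\sum_{x\in p}w(x)$, and let $d_w(x,y)$ be the least $w(p)$ over paths from $x$ to $y$. Applying (G2) to $d_w(x,\cdot)$ gives a function $W$ with
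\begin{equation}\label{metric}
d_w(x,y)\le d(x,y)\bigl(W(x)+W(y)\bigr)\quad(x\ne y),\qquad\|W\|^2\le C\cE(F).
\end{equation}
Lattice versions of the next lemma appear in \cite{MR,CH,Ho}.

\begin{lemma}\label{words}
(a) If $p$ is a simple path of odd length from $x$ to $y$, then $\|\tau_{xy}F_x-F_y\|\le Cw(p)$.

(b) If $x,y_1,y_2,y_3$ are distinct, then $\|(y_1\,y_2\,y_3)F_x-F_x\|\le C\sum_ld_w(x,y_l)$.
\end{lemma}

\begin{proof}
(a) Let $p=(z_0,\dots,z_l)$, and let $\sigma$ be the effect of walking the hole along $p$. The permutation $\sigma'=\sigma\tau_{xy}\sigma$ sends $z_0$ to $z_l$, $z_1$ to $z_{l-1}$, and $z_i$ to $z_{i-2}$ for $i\ge2$. It is obtained by applying the local permutations $(z_i\,z_{i+2})(z_{i+1}\,z_{i+3})$ for $i=0,2,\dots,l-3$, and then the move $(z_{l-1}\,z_l)$. Since $\tau_{xy}=\sigma(\sigma')^{-1}\sigma$, the bound follows from (\ref{tele}).

(b) Take a walk $z_0=x,z_1,\dots$ that visits $y_1,y_2,y_3$ and has weight at most $2\sum_ld_w(x,y_l)$. Move the hole from $z_{i-1}$ to $z_i$ by an odd permutation supported in $B(z_i,6)$. Choose it so that each of our three tiles that lies in this ball ends in $B(z_i,5)$. There is room to do so, and two other tiles can be used to adjust the sign. A tile stays in place until it is picked up, and afterwards stays within distance $5$ of the hole. At the end of the walk, cycle the three tiles by a local permutation, and then reverse all the earlier moves.
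\end{proof}

For $U\subset V$, let $\cK_U$ be the identity minus the average of all $3$-cycles on $U$. By Lemma \ref{words}(b) and (\ref{metric}), a set $B$ of diameter $r$ with $|B|\ge4$ satisfies
\begin{equation}\label{three}
\sum_{h\in B}\ip{F_h}{\cK_{B\setminus h}F_h}\le Cr^2\sum_{x\in B}W(x)^2 .
\end{equation}

Let $|U|=n$. On an irreducible representation of ${\rm Sym}(U)$, the sum of the $n(n-1)(n-2)/3$ three-cycles acts as the sum of the squared contents of the diagram minus $\binom n2$ (Frobenius' formula). Suppose the longest row or column has length $n-l$. In a standard tableau the $i$th box has content at most $\min(i,n-l)-1$ in absolute value. Comparing with the trivial representation, we get
\begin{equation}\label{char}
\cK_U\ge(l/n)^3 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{odd}]
Let $F\in\sgn\cdot\cF_k$, viewed as a function on $\cX$. Let $z_0=x,z_1,\dots,z_{l+1}$ be the vertices of a shortest odd cycle, so that $l$ is odd and $l\le2D$. Apply Lemma \ref{words}(a) to $(z_0,\dots,z_l)$, and return the hole to $x$ through $z_{l+1}$. The net effect is the transposition $(z_l\,z_{l+1})$. Any other transposition fixing $x$ differs from it by at most two $3$-cycles. By Lemma \ref{words} and Cauchy--Schwarz,
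\[
\|\tau_{ab}F_x-F_x\|^2\le CD\,\cE(F)\qquad\mbox{for all }a,b\ne x.
\]
But $\tau_{ab}F_x=-F_x$ on configurations where none of the $k$ tiles is at $a$ or $b$. So for some $a,b$ the left side is at least $\|F_x\|^2$. Since $\|F_y\|\le\|F_x\|+\sqrt{D\cE(F)}$ for all $y$, we get $\|F\|^2\le CND\,\cE(F)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{many}]
The first claim follows from (\ref{three}) with $B=V$, together with (\ref{char}). For the second, we show that for fixed $a,\kappa>0$ and large $N$,
\begin{equation}\label{count}
\#\{\mbox{eigenvalues of $L$ that are at most }a\gamma_G\}\le N^{(a+3\kappa)N}.
\end{equation}
This suffices. By (\ref{slower}), $2T\gamma_G\ge(1+c)N\log N$. So the eigenvalues in $[a\gamma_G,(a+\kappa)\gamma_G]$ contribute at most $N^{(4\kappa-ca)N}$ to the trace. Only $a\ge c\epsilon^3$ occurs, so this tends to $0$ if $\kappa$ is small. The eigenvalues above $\gamma_G$ contribute at most $N!\,N^{-(1+c)N}$.

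To prove (\ref{count}) we may assume $a\le1$. The idea is that a function of low energy keeps the hole out of the regions where it is sensitive to the order of the tiles, and this costs at least $\gamma_G$ times their share of the volume. We use the IMS localization method from the theory of Schr\"odinger operators.

Take the partition (G3) with $r=\delta D$, where $\delta$ is small and fixed. It has $O_\delta(1)$ cells, each of size at least $c\delta^\beta N$. Choose smooth $\chi_0,\chi_1$ with $\chi_0^2+\chi_1^2=1$, such that $\chi_1=0$ below $\kappa^3/2$ and $\chi_1=1$ above $\kappa^3$. For a set $\cI$ of cells, with union $U_\cI$, define
\[
F^\cI_h=\prod_{Q\in\cI}\chi_1(\cK_{Q\setminus h})\prod_{Q\notin\cI}\chi_0(\cK_{Q\setminus h})\,F_h .
\]
The factors commute, and the squares of these products sum over $\cI$ to the identity.

Let $F$ be a unit vector in the span of the eigenvectors counted in (\ref{count}). The difference $\tau_e\cK_{Q\setminus h'}\tau_e-\cK_{Q\setminus h}$ vanishes unless $e$ is cut, and then its norm is $O(1/|Q|)$. Smooth functions are operator Lipschitz on bounded sets. There are $O_\delta(N/D)$ cut edges, so (\ref{flat}) gives
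\[
\Bigl(\sum_\cI\cE(F^\cI)\Bigr)^{1/2}\le\cE(F)^{1/2}+O_{\delta,\kappa}(N^{-1}D^{-1/2})\le\bigl((a+o(1))\gamma_G\bigr)^{1/2}.
\]
Put $u_\cI(h)=\|F_h^\cI\|$. Then $\cE_G(u_\cI)\le\cE(F^\cI)$, and
\[
\cE_G(u_\cI)/\gamma_G\ge\|u_\cI\|^2-\frac1N\Bigl(\sum_hu_\cI(h)\Bigr)^2\ge\frac{|U_\cI|}N\|u_\cI\|^2-3\|u_\cI\|\,\|u_\cI{\bf 1}_{U_\cI}\| .
\]
By (\ref{three}),
\[
\sum_\cI\|u_\cI{\bf 1}_{U_\cI}\|^2=\sum_Q\sum_{h\in Q}\|\chi_1(\cK_{Q\setminus h})F_h\|^2\le C\delta^2/\kappa^3 .
\]
Summing over $\cI$ and choosing $\delta$ small, we obtain
\[
\sum_h\sum_Q\frac{|Q|}N\|\chi_1(\cK_{Q\setminus h})F_h\|^2\le a+\kappa .
\]

By the minimax principle, it remains to count the eigenvalues at most $a+\kappa$ of this last form. Fix the position of the hole and the set of tiles in each cell; there are $e^{O_\delta(N)}$ choices. What remains is the tensor product of the regular representations of the groups ${\rm Sym}(Q\setminus h)$. The cells on which $\cK_{Q\setminus h}\ge\kappa^3$ have total size at most $(a+\kappa)N$, and contribute a factor at most $N^{(a+\kappa)N}$ to the dimension. By (\ref{char}) and Young's rule, each other cell contributes at most $2^{|Q|+1}N^{\kappa|Q|}$. This proves (\ref{count}).
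\end{proof}

\section{Comparison of $k$ tiles with independent tiles}\label{indep}
We need flows on the pair graph that represent the slow modes of one tile, and that put little weight on a small set of tile positions far from the hole. The following lemma is proved in Appendix A.

\begin{lemma}\label{flows}
Let $K\ge3$. There are $R\le K^C$ and functions $\Theta_j$ on $E\times V$, $1\le j\le J_K$, with the following properties.
\begin{enumerate}
\item[(a)] For all $U\in\cF_1$, $\ \sum_{e,x}\Theta_j(e,x)\nabla_eU(x)=\frac{\sqrt{\mu_j}}M\sum_{h,x}\ph_j(x)U(h,x)$.
\item[(b)] $\sum_{j,l}|\ip{\Theta_j}{\Theta_l}-\delta_{jl}|\le K^{-2}+K^CN^{-c}$.
\item[(c)] Let $\vartheta=\sum_j|\Theta_j|$. There are nonnegative functions $\alpha,\alpha_1,\dots,\alpha_N$ on $E$ such that
\[
\sum_{x\in X}\vartheta(e,x)\le\alpha(e){\bf 1}\{d(h,X)\le R\}+\alpha_k(e)\qquad\mbox{whenever }|X|\le k .
\]
They satisfy $\|\alpha_k\|^2\le K^C(k/N)^c$, and $\sum_eb(e)\alpha(e)^2\le K^C(\|b\|_1/N)^c$ for all $b:E\to[0,1]$.
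\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{few}]
Put $\varepsilon=k/N$ and $K=\varepsilon^{-c_0}$, where $c_0$ is a small constant chosen at the end. We write $\delta$ for any quantity bounded by $K^C\varepsilon^c$, with $C,c$ independent of $c_0$. Let $\cE$ denote the energy of $L^\pm$, so that $\cE(F)\le5k\gamma\le C\varepsilon/D^2$. The bound (\ref{flat}) and the results of Section \ref{cycles} apply to $F$, or to $\sgn\cdot F$.

\medskip\noindent{\bf Step 1: the hole is nearly independent of the tiles.}
Given $x\ne y$, take a simple path realizing $d_w(x,y)$. If its length is odd, apply Lemma \ref{words}(a) to it. If its length is even, apply the lemma to all but the last edge, and then move along that edge. In both cases we get a permutation $\sigma$ supported in $\{x\}\cup B(y,1)$ and a sign $s_{xy}$ with $\|s_{xy}F_x\circ\sigma^{-1}-F_y\|\le Cd_w(x,y)$. For $L^+$ the sign is $+1$, and we put $s_{xx}=1$.

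The part of $F_x$ on which $X$ avoids $B(y,1)$ is unchanged by $\sigma$. The squared norm of the other part, summed over $y$, is at most $Ck\|F_x\|^2$. So (\ref{metric}) gives
\begin{equation}\label{hole}
\frac1N\sum_{x,y}\|F_y-s_{xy}F_x\|^2\le C\varepsilon .
\end{equation}
This proves the second claim of the lemma. Each $X$ is within distance $R+2$ of at most $K^Ck$ vertices, so comparing $F_y$ with $F_x$ for a uniform $x$ also gives
\begin{equation}\label{near}
\sum_y\sum_XF(y,X)^2\,{\bf 1}\{d(y,X)\le R+2\}\le\delta .
\end{equation}

\medskip\noindent{\bf Step 2: few tiles are in fast modes.}
Let $\Pi$ be the projection onto the span of the $\ph_j$ with $j>J_K$, and let $\Pi_i$ be $\Pi$ acting on $x_i$. We claim that
\begin{equation}\label{fast}
\sum_i\|\Pi_iF\|^2\le k(C/K+\delta).
\end{equation}
Let $r=D/\sqrt K$, and let $z$ range over a maximal $r$-separated set. The balls $B(z,5r)$ have bounded overlap and size at least $N/K^C$. For $c_0$ and $\epsilon_0$ small, $r\ge1$ and this size exceeds $2k+4$. Write $\Var_B(u)=\sum_{x\in B}(u(x)-u_B)^2$. Take a partition of unity $\chi_z$ with $\chi_z$ supported in $B(z,2r)$ and $C/r$-Lipschitz, and put $u_*=\sum_z\chi_zu_{B(z,r)}$. Since $\cL\le L_G$,
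\[
\|\Pi u\|^2\le2\|u-u_*\|^2+Cr^2\cE_G(u_*)\le C\sum_z\Var_{B(z,5r)}(u).
\]

Fix $B=B(z,5r)$. Write $F_h(a,Y)$ for the value of $F_h$ when $x_i=a$ and the other tiles are at $Y$. Consider the quadratic form
\[
O_B(F_h)=\frac1{2|B|}\sum_i\sum_Y\sum_{a,b\in B}\bigl(F_h(a,Y)-F_h(b,Y)\bigr)^2\le k\|F_h\|^2 .
\]
Suppose that $h\in B$. The terms with $a$ or $b$ in $Y\cup\{h\}$ total at most $k^2\|F_h\|^2/|B|$. Any other nonzero difference is produced by a $3$-cycle on $a$, $b$ and a third point of $B$ outside $Y\cup\{h\}$, and there are at least $|B|/2$ choices for that point. For a given $3$-cycle and a given $a$, different pairs $(i,Y)$ give different states. Hence
\[
O_B(F_h)\le C|B|\ip{F_h}{\cK_{B\setminus h}F_h}+k^2\|F_h\|^2/|B| .
\]
Compare each $F_y$ with $F_h$ for a uniform $h\in B$. By (\ref{hole}) and (\ref{three}),
\[
\sum_yO_B(F_y)\le\frac{2N}{|B|}\sum_{h\in B}O_B(F_h)+k\delta\le CNr^2\sum_{x\in B}W(x)^2+k\delta .
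\]
Summing over $z$ proves (\ref{fast}), because $Nr^2\cE(F)\le Ck/K$.

\medskip\noindent{\bf Step 3: the energies of the slow modes add.}
For $1\le j\le J_K$, let $f_{ij}(h,Y)=\sum_x\ph_j(x)F(h,x,Y)$, where $x$ is the position of tile $i$. We claim that
\begin{equation}\label{slow}
\cE(F)\ge\Lambda-k\gamma(K^{-1}+\delta),\qquad\mbox{where }\Lambda=\frac1M\sum_{i,j}\mu_j\|f_{ij}\|^2 .
\end{equation}
Let $X_{-i}$ be $X$ with $x_i$ removed, and define $\Xi=\sum_i\Xi_i$ by
\[
\Xi_i(e,X)=\sum_j\sqrt{\mu_j}\,\Theta_j(e,x_i)f_{ij}(h,X_{-i}).
\]
We shall use the inequality $\cE(F)\ge2\ip{\nabla F}\Xi-\|\Xi\|^2$.

We first bound the interaction between tiles. If $b:E\to[0,C]$ satisfies $\|b\|_1\le N\delta$, then Lemma \ref{flows}(c) and Cauchy--Schwarz give
\begin{equation}\label{ui}
\sum_e\bigl(\alpha(e)+\alpha_N(e)\bigr)\bigl(b(e)\alpha(e)+\alpha_k(e)\bigr)\le\delta .
\end{equation}
Put $p_e(X)=F(h,X)^2+F(h',\tau_eX)^2$. By (\ref{flat}) and (\ref{near}) we may take $b(e)=N\sum_{d(h,X)\le R}p_e(X)$. This gives
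\begin{equation}\label{crowd}
\sum_e\Bigl(\sum_x\vartheta(e,x)\Bigr)\sum_Xp_e(X)\sum_i\vartheta(e,x_i)\le\delta/N .
\end{equation}

\emph{The inner product.} Let $U_{ij}(h,x)=\sum_YF(h,x,Y)f_{ij}(h,Y)$. Then
\[
\nabla_eU_{ij}(x)=\sum_Yf_{ij}(h,Y)\nabla_eF(x,Y)\pm\sum_YF(h',\tau_ex,\tau_eY)\nabla_ef_{ij}(Y).
\]
Here the gradients on the right carry the sign $\pm$, and the one on the left carries the sign $+$. Lemma \ref{flows}(a) therefore gives
\[
\ip{\nabla F}\Xi=\Lambda\mp\sum_{i,j}\sqrt{\mu_j}\,\ip{\nabla f_{ij}}{\Gamma_{ij}},\qquad
\Gamma_{ij}(e,Y)=\sum_x\Theta_j(e,x)F(h',\tau_ex,\tau_eY).
\]
By Cauchy--Schwarz and (\ref{crowd}), $\sum_i\|\Gamma_{ij}\|^2\le\delta/N$. Also
\[
\|\nabla_ef_{ij}\|\le\|\nabla_eF\|+|\ph_j(h)-\ph_j(h')|\,\|F_h\|,
\]
so $\|\nabla f_{ij}\|^2\le CKk\gamma$ by (\ref{flat}). Since $\mu_j\le KN\gamma$, we get $\ip{\nabla F}\Xi\ge\Lambda-k\gamma\delta$.

\emph{The cross terms.} We have $\Xi_i(e,X)^2\le K\mu_1\vartheta(e,x_i)^2\sum_xF(h,x,X_{-i})^2$. The arithmetic-geometric mean inequality gives
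\[
\sum_{i\ne i'}|\ip{\Xi_i}{\Xi_{i'}}|\le K\mu_1\sum_{i\ne i'}\sum_{e,X}\vartheta(e,x_i)\vartheta(e,x_{i'})\sum_xF(h,x,X_{-i})^2 .
\]
For each $i$, sum over $x_i$ first and apply (\ref{crowd}). The total is at most $k\gamma\delta$.

\emph{The diagonal terms.} Put $m_{ijl}(h)=\ip{f_{ij}(h,\cdot)}{f_{il}(h,\cdot)}$, so that
\[
\|\Xi_i\|^2=\sum_{j,l}\sqrt{\mu_j\mu_l}\sum_{e,x}\Theta_j(e,x)\Theta_l(e,x)\,m_{ijl}(h).
\]
The quantity $m_{ijl}(h)$ is a fixed quadratic form of norm at most $1$, evaluated at $F_h$. Let $\bar m_{ijl}$ be its average over $h$, so that $|\bar m_{ijl}|\le1/N$. By (\ref{flat}) and (\ref{hole}), the function $b(e)=N|m_{ijl}(h)-\bar m_{ijl}|$ is bounded and has $\|b\|_1\le CN\sqrt\varepsilon$. Also $\sum_x\vartheta(e,x)^2\le(\alpha(e)+\alpha_N(e))(\alpha(e)+\alpha_k(e))$. So by (\ref{ui}), replacing $m_{ijl}(h)$ by $\bar m_{ijl}$ changes $\|\Xi_i\|^2$ by at most $\gamma\delta$. Lemma \ref{flows}(b) now gives
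\[
\sum_i\|\Xi_i\|^2\le\Lambda+k\gamma(K^{-1}+\delta).
\]
This proves (\ref{slow}).

Finally, $\ip F{\cL_kF}\le\Lambda+3\gamma\sum_i\|\Pi_iF\|^2$. By (\ref{fast}) and (\ref{slow}), this is at most $\cE(F)+Ck\gamma(K^{-1}+K^C\varepsilon^c)$. Choose $c_0$ so small that $K^C\varepsilon^c\le K^{-1}$, and then $\epsilon_0$ so small that $K\ge3$.
\end{proof}

\section{Lower bound}\label{lower}
Lemma \ref{trial} supplies the slowly decaying functions that keep the chain away from equilibrium. They are products of one-tile eigenfunctions.

\begin{proof}[Proof of Lemma \ref{trial}]
By (\ref{corr}) and (\ref{sup}), $\|\Phi_j(h,\cdot)-\ph_j\|=O(N^{-c})$ for all $h$ and all $j\le J$. Let $u_j(h,\cdot)$ be $\Phi_j(h,\cdot)$ divided by its norm. Then $\cE(u_j)\le(1+O(N^{-c}))\mu_j$. Let $\Psi_0\in\cF_k$ be the restriction of $N^{-1/2}\prod_iu_{j_i}(h,x_i)$ to distinct coordinates. Then $\|\Psi_0-\psi\|=O(N^{-c})$ and $\|\psi\|=1+O(1/N)$.

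For real unit vectors $a_i,b_i$ we have
\[
\Bigl\|\bigotimes_ia_i-\bigotimes_ib_i\Bigr\|^2=2-2\prod_i\ip{a_i}{b_i}\le\sum_i\|a_i-b_i\|^2 .
\]
Restriction to distinct coordinates commutes with $\nabla_e$. So $\cE(\Psi_0)\le N^{-1}\sum_i\cE(u_{j_i})$.

The projection onto $\cH_k$ commutes with $L$, and hence does not increase energy. We can take $\Psi$ to be the normalized projection of $\Psi_0$, provided that $\psi$ is within $O(N^{-1/2})$ of $\cH_k$.

Let $E_i$ be the projection of $\cF_k$ that averages $x_i$ over its $N-k$ allowed values. Then $\cH_k$ is the kernel of $\sum_iE_i$. In terms of transpositions of tile labels,
\[
(N-k)\sum_iE_i=k+\sum_{i\le k<l}(i\;l).
\]
The last sum is the sum of all transpositions of $\{1,\dots,M\}$, minus the corresponding sums for $\{1,\dots,k\}$ and $\{k+1,\dots,M\}$. These three sums commute and have integer eigenvalues. So the nonzero eigenvalues of $\sum_iE_i$ are at least $1/N$. On the other hand $\|E_i\psi\|=O(1/N)$, because each $\ph_j$ has sum zero and is $O(N^{-1/2})$ pointwise. Hence the squared distance from $\psi$ to $\cH_k$ is at most $N\sum_i\|E_i\psi\|^2=O(1/N)$.
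\end{proof}

\section{Appendix A: Flows for one tile}
We first show that the energy of a slow mode cannot concentrate on a small set. This is an estimate of Meyers' type \cite{Me}, and we prove it by the Lipschitz truncation method (see \cite{Le}).

\begin{lemma}\label{meyers}
For $j\ge1$ and $b:V\to[0,1]$, we have $\sum_xb(x)g_j(x)^2\le C\mu_j\bigl(\|\ph_j\|_\infty^2\|b\|_1\bigr)^c$.
\end{lemma}

\begin{proof}
Drop the index $j$. By (\ref{corr}), $|\nabla\ph|\le w$, where $w(x)=C\max_{B(x,1)}g$ and $C\ge1$. Let $\ell\ge\ell_0:=C_2\sqrt\mu\,\|\ph\|_\infty$, and let $O=\{\Mx w>\ell\}$. For a large constant $C_2$ we have $O\ne V$, since $|O|\le C\mu/\ell^2$.

By (G2), $\ph$ is $C\ell$-Lipschitz on $V\setminus O$. Extend it from there to a $C\ell$-Lipschitz function $u$ on $V$ with $\|u\|_\infty\le\|\ph\|_\infty$. Let $U(h,x)=u(x)$ on the fibers over $O$, and $U=\Phi$ on the other fibers. At most $C|O|$ of the edges meeting fibers over $O$ have $\nabla U\ne0$, and on them $|\nabla U|\le C\ell$ by (\ref{corr}). Test (\ref{weak}) against $\Phi-U$. The right side is at most $2\mu\|\ph\|_\infty^2|O|$, so $\sum_Og^2\le C\ell^2|O|$. By (G2) again,
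\[
\sum_{g>\ell}g^2\le C\ell^{2-q}\sum_{g>c\ell}g^q .
\]
Multiply by $s\ell^{s-1}$, where $0<s\le1$, and integrate over $\ell\ge\ell_0$. Since $q<2$, this gives
\[
\sum g^{2+s}\le\ell_0^s\sum g^2+Cs\sum g^{2+s}.
\]
For a small constant $s$ we get $\sum g^{2+s}\le4\mu\ell_0^s$. H\"older's inequality finishes the proof.
\end{proof}

Next we show that at most vertices the hole gains little from long detours. Let $\rho_x^R$ be defined like $\rho_x$, using only flows inside $B(x,R)$.

\begin{lemma}\label{local}
For $R\ge C$ there is $b:V\to[0,1]$ with $\|b\|_1\le CN/R$ such that $\rho_x^R(a)-\rho_x(a)\le Cb(x)\|a\|^2$ for all $x$ and $a$.
\end{lemma}

\begin{proof}
Take the partition (G3) with $r=R/4$. Let $\Pi$ be the projection onto the divergence-free flows on $G$, and $\Pi'$ the projection onto those that vanish on the cut edges. Then $\Pi-\Pi'$ is a projection of rank at most $CN/R$. So $b(x)=\max_{e\ni x}(\Pi-\Pi')(e,e)$ has the required sum.

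The optimal flow for $\rho_x(a)$ is the gradient of a function $u$ on $G-x$. Put $u(x)=u(x^+)$. There is a flow $\zeta$ on the edges at $x$, with $\|\zeta\|\le C\|a\|$, such that $\theta=\nabla u+\zeta$ is divergence-free on $G$. Since $\Pi$ kills gradients, $\theta=\Pi\zeta$. The flow $\theta'=\Pi'\zeta$ lives in the cell of $x$, and $\|\theta-\theta'\|^2\le Cb(x)\|a\|^2$.

By adding flows around short cycles through $x$, given by (C), we can make $\theta'$ agree with $\theta$ on the edges at $x$ while keeping this bound. Its restriction to $G-x$ then has divergence $a$. The claim follows from Pythagoras' theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flows}]
We build $\Theta_j$ from a local part and a small global part.

\medskip\noindent{\bf The local part.}
In the fiber over $x$, the function $\Phi_j$ is harmonic except at the neighbors of $x$. So $\nabla\Phi_j$ is there the optimal flow for some $\rho_x(a)$ with $\|a\|\le Cg_j(x)$. Replace it by the optimal flow for $\rho_x^R(a)$, in every fiber, and call the result $\Theta_j'$. This flow has the same divergence as $\nabla\Phi_j$, and
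\[
|\Theta'_j(e,x)|\le Cg_j(x){\bf 1}\{d(h,x)\le R\},\qquad\|\Theta_j'-\nabla\Phi_j\|^2\le K^CR^{-c}\mu_j .
\]
The second bound follows from Pythagoras' theorem, Lemmas \ref{meyers} and \ref{local}, and (\ref{sup}).

\medskip\noindent{\bf The global part.}
Given $u$ on $G-x$, put $u(x)=u(x^+)$. By (D), (P) and (C), for $s\ge1$ the difference $|u_{B(x,s)}-u_{B(x,s/2)}|$ is at most $Cs|B(x,s)|^{-1/2}$ times the norm of $\nabla u$ on $B(x,Cs)-x$. By duality, the difference of the two averages equals $\ip{\theta^{x,s}}{\nabla u}$ for a flow $\theta^{x,s}$ on $B(x,Cs)-x$ with $\|\theta^{x,s}\|^2\le Cs^2/|B(x,s)|$. Let $\theta^x=\frac NM\sum_s\theta^{x,s}$, where $s=1,2,4,\dots$ runs up to $2D$. Then
\[
\ip{\theta^x}{\nabla u}=u_{V\setminus x}-u(x^+).
\]
If $|X|\le k$, then by (D) and (G1),
\[
\sum_{x\in X\cap B(h,Cs)}|B(x,s)|^{-1}\le C\min\bigl(1,(k/N)(D/s)^\beta\bigr)\le C(k/N)^{1/\beta}D/s .
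\]
Also $\sum_{e,x}|B(x,s)|\,\theta^{x,s}(e)^2\le CNs^2$. Apply Cauchy--Schwarz in $x$ and sum over $s$. We find that $\Sigma_k(e)=\max_{|X|\le k}\sum_{x\in X}|\theta^x(e)|$ satisfies
\begin{equation}\label{spread}
\|\Sigma_k\|\le CD\sqrt N\,(k/N)^{1/2\beta}.
\end{equation}

\medskip\noindent{\bf Conclusion.}
Define
\[
\Theta_j(e,x)=\mu_j^{-1/2}\Theta_j'(e,x)+\mu_j^{1/2}\ph_j(x)\theta^x(e).
\]
Part (a) follows from (\ref{weak}). By (\ref{sup}), $\mu_j^{1/2}|\ph_j|\le K^C/D\sqrt N$. Since $\sum_x\theta^x(e)^2\le\Sigma_1(e)\Sigma_N(e)$, (\ref{spread}) shows that the second term has norm at most $K^CN^{-c}$. So each $\Theta_j$ is within $K^C(R^{-c}+N^{-c})$ of $\mu_j^{-1/2}\nabla\Phi_j$. These last vectors are orthonormal by (\ref{weak}). Taking $R$ to be a large fixed power of $K$ gives (b).

For (c), take $\alpha_k=K^C\Sigma_k/D\sqrt N$ and $\alpha(e)=C\sum_j\sum_{x\in B(h,R)}\mu_j^{-1/2}g_j(x)$. The bound on $\alpha_k$ is (\ref{spread}). The bound on $\alpha$ follows from Cauchy--Schwarz and Lemma \ref{meyers}, applied to the function $x\mapsto\max\{b(e):d(h,x)\le R\}$.
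\end{proof}

\section{Appendix B: Tori and boxes}
\begin{proof}[Proof of Corollary \ref{lattice}]
We show that, on functions of sum zero,
\begin{equation}\label{homog}
\|\cL^{-1}-\kappa_dL_G^{-1}\|=O(n^{2-c}).
\end{equation}
On $\Z^d$ the forms $\rho_0^R$ decrease to a form $\rho$. Lemma \ref{local}, applied to large tori, shows that $\|\rho_0^R-\rho\|\le C/R$. Now apply the same lemma to $G$ with $R=\sqrt n$. We get a function $b_0:V\to[0,1]$ of mean $O(n^{-1/2})$, equal to $1$ within distance $R$ of the boundary, with $\|\rho_x-\rho\|\le Cb_0(x)$ elsewhere. By reflection symmetry, the bilinear form of $\rho$ satisfies
\begin{equation}\label{dipole}
\rho(u,\delta_{e_i}-\delta_{-e_i})=\tfrac12(\kappa_d-1)\bigl(u(e_i)-u(-e_i)\bigr).
\end{equation}

Let $f$ be a unit vector of sum zero, let $\theta$ be the minimizer in (\ref{thomson}), and let $\theta^0$ be the electrical flow on $G$ with divergence $f$. Both flows have norm $O(n)$. The discrete derivatives of $\theta^0$ have norm $O(1)$, by Fourier series; for the box, first reflect to the torus of side $2n$. So, up to an error of norm $O(1)$, each $\theta^0(x,\cdot)$ is a combination of the dipoles in (\ref{dipole}). The Poincar\'e inequality on cubes of side $r$ gives
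\[
\sum_xb_0(x)\|\theta^0(x,\cdot)\|^2\le Cr^2+Cn^{3/2}(n/r)^d,
\]
which is $O(n^{2-c})$ for $r=n^{1-1/4d}$. Since $\theta-\theta^0$ is divergence-free and each edge has two ends,
\[
\cR(\theta)=\cR(\theta,\theta^0)=\kappa_d\ip\theta{\theta^0}+O(n^{2-c})=\kappa_d\|\theta^0\|^2+O(n^{2-c}).
\]
This proves (\ref{homog}).

The gap of $L_G$ is $a\pi^2n^{-2}(1+O(n^{-2}))$. It has multiplicity $b$, and the next eigenvalue is asymptotically twice as large. Hence
\[
\lambda=(1+O(n^{-c}))\frac{a\pi^2}{4d\kappa_dn^{d+2}},\qquad v(2t)\to be^{-s}.
\]
Theorem \ref{main} now gives the first two limits and the upper bound in the third. By (\ref{homog}), the functions $\ph_1,\dots,\ph_b$ are within $o(1)$ of the first eigenspace of $L_G$. Reflection through the center of the box, or translation of the torus by $\lfloor n/2\rfloor$ in every coordinate, acts on that space as $-1+o(1)$. Apply this map to $\eta$, and correct the parity by exchanging two tiles. We get $\xi\in\Omega$ with $S_{2t}(\eta,\xi)\to-be^{-s}$, which gives the third limit.

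For $d=2$, the resistance between $e_1$ and $-e_1$ in $\Z^2$ has the classical value $2-4/\pi$. By symmetry it is the parallel combination of $\kappa_2-1$ and a path of resistance $2$. Hence $\kappa_2=\pi-1$.
\end{proof}

\noindent{\bf Remark:} The $L^2$ statement in Theorem \ref{main} does not extend to every $L^p$ with $p<\infty$. On $\Z_n^d$, up to the time $t$ of Corollary \ref{lattice}, the hole stays in the slab of width $2n/3$ centered at its starting point with probability at least $N^{-(9\kappa_d/32+o(1))N}$. The tiles outside the slab are then unmoved, an event of stationary probability $N^{-(1/3+o(1))N}$. By H\"older's inequality, the $L^p$ distance at time $t$ diverges if $1-1/p>27\kappa_d/32$. There are $2d-2$ disjoint paths of length $4$ from $e_1$ to $-e_1$ avoiding the origin, so $\kappa_d\le1+2/(d-1)$. Divergence therefore occurs for $d\ge13$ and large $p$.

\begin{thebibliography}{99}
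\bibitem{CLR} P. Caputo, T. Liggett and T. Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{CH} Y. Chu and R. Hough. Solution of the 15 puzzle problem. arXiv:1908.07106.
\bibitem{CS} T. Coulhon and L. Saloff-Coste. Vari\'et\'es riemanniennes isom\'etriques \`a l'infini. \emph{Rev. Mat. Iberoamericana} 11 (1995).
\bibitem{De} T. Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoamericana} 15 (1999).
\bibitem{Di} P. Diaconis. \emph{Group Representations in Probability and Statistics.} IMS, 1988.
\bibitem{DS} P. Diaconis and L. Saloff-Coste. Nash inequalities for finite Markov chains. \emph{J. Theoret. Probab.} 9 (1996).
\bibitem{HK} P. Haj\l asz and P. Koskela. Sobolev met Poincar\'e. \emph{Mem. Amer. Math. Soc.} 145 (2000).
\bibitem{Hoe} W. Hoeffding. A combinatorial central limit theorem. \emph{Ann. Math. Statist.} 22 (1951).
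\bibitem{Ho} B. Hough. Cutoff for the sliding puzzle with one blank: the torus, the square board, and higher dimensions. arXiv:2612.35417.
\bibitem{KZ} S. Keith and X. Zhong. The Poincar\'e inequality is an open ended condition. \emph{Ann. of Math.} 167 (2008).
\bibitem{La} H. Lacoin. The cutoff profile for the simple exclusion process on the circle. \emph{Ann. Probab.} 44 (2016).
\bibitem{Le} J. Lewis. On very weak solutions of certain elliptic systems. \emph{Comm. Partial Differential Equations} 18 (1993).
\bibitem{Me} N. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{MR} B. Morris and A. Raymer. The mixing time of the fifteen puzzle. arXiv:1307.7137.
\bibitem{Te} L. Teyssier. Limit profile for random transpositions. \emph{Ann. Probab.} 48 (2020).
\bibitem{DW} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004).
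\bibitem{RW} R. M. Wilson. Graph puzzles, homotopy, and the alternating group. \emph{J. Combin. Theory Ser. B} 16 (1974).
\end{thebibliography}
\end{document}
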